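\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\Hy{\mathbb{H}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\A{\mathbb{A}}
\newcommand\cO{\mathcal{O}}
\newcommand\hO{\widehat{\mathcal{O}}}
\newcommand\cH{\mathcal{H}}
\newcommand\fp{\mathfrak{p}}
\newcommand\N{\mathrm{N}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\ind}{ind}

\begin{document}
\title[Short geodesics in congruence coverings]{Short geodesics in congruence coverings of hyperbolic manifolds}
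\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Up to an additive constant, the systole of a closed hyperbolic $n$-manifold is at most $\frac{2}{n-1}$ times the logarithm of its volume. The principal congruence coverings of an arithmetic manifold of simplest type only attain the constant $\frac{8}{n(n+1)}$. We show that other congruence coverings cannot close this gap: for every closed arithmetic hyperbolic manifold of large dimension, the best constant over all congruence coverings has order $n^{-2}$. For the simplest type it is at most $\frac{32}{(n-7)(n-9)}$. In this case we also prove that every congruence covering of degree $d$ contains a totally geodesic surface of area at most a constant times $d^{O(1/n^2)}$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{closed hyperbolic $n$-manifold} is a compact quotient $M=\Gamma\backslash\Hy^n$ of hyperbolic space by a discrete torsion-free group of isometries. Its \emph{systole} $\sys(M)$ is the length of a shortest closed geodesic. Every open ball of radius $\sys(M)/2$ is embedded in $M$, and a comparison of volumes gives
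\begin{equation}\label{ball}
\sys(M)\le \frac{2}{n-1}\log\vol(M)+c_n .
\end{equation}

The classical examples whose systole does grow logarithmically are congruence coverings of an arithmetic manifold (see \cite[3.C.6]{Gro96}, and \S\ref{cong} for the definition). For the \emph{principal} congruence coverings $M_I\to M$, the rate of growth is well understood.

\begin{example}\label{known}
The following hold for closed $M$, along suitable sequences of ideals $I$.
\begin{enumerate}[label=(\roman*)]
\item For $n=2$, one has $\sys(M_I)\ge\frac43\log\vol(M_I)-c$, by Buser and Sarnak \cite{BS94} and Katz, Schaps and Vishne \cite{KSV07}. Makisumi \cite{Mak13} showed that $\frac43$ is optimal for these coverings.
\item For $n=3$, the same inequality holds with the constant $\frac23$ \cite{KSV07}.
\item If $M$ is of \emph{simplest type}, that is, defined by a quadratic form, then Murillo \cite{Mur19} proved that
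\[\sys(M_I)\ge\frac{8}{n(n+1)}\log\vol(M_I)-c.\]
In the appendix to \cite{Mur19}, D\'oria and Murillo show that this constant is optimal for principal coverings.
\end{enumerate}
\end{example}

In high dimension, item (iii) misses \eqref{ball} by a factor of about $n/4$. One is led to ask whether the many non-principal congruence coverings make up for it. Put
\[\kappa(M)=\limsup_{\vol(M')\to\infty}\frac{\sys(M')}{\log\vol(M')},\]
where $M'$ runs over \emph{all} congruence coverings of $M$, regular or not. The problem is to locate the order of $\kappa(M)$ between $n^{-2}$ and $n^{-1}$.

As far as we know, \eqref{ball} is the only upper bound in the literature. The problem cannot be reduced to principal coverings by bounding the level in terms of the degree, as in \cite{Lub95}. Indeed, a covering of prime level $\fp$ may have degree close to $\N(\fp)^{n-1}$, whereas the principal one has degree close to $\N(\fp)^{n(n+1)/2}$.

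We prove that the order is $n^{-2}$. Our first theorem treats the simplest type, which includes all arithmetic manifolds of even dimension.

\begin{theorem}\label{main}
Let $M$ be a closed arithmetic hyperbolic manifold of simplest type and dimension $n\ge10$. Every congruence covering $M'\to M$ satisfies
\[\sys(M')\le\frac{32}{(n-7)(n-9)}\log\vol(M')+c,\]
where $c$ depends only on $M$. Consequently,
\[\frac{8}{n(n+1)}\le\kappa(M)\le\frac{32}{(n-7)(n-9)} .\]
\end{theorem}

This improves on \eqref{ball} for every $n\ge30$. It says that principal coverings are optimal among all congruence coverings up to a factor which tends to $4$. We do not determine the exact value of $\kappa(M)$. The order of magnitude is the same for the remaining arithmetic manifolds.

\begin{theorem}\label{all}
Every closed arithmetic hyperbolic manifold $M$ of dimension $n\ge25$ satisfies
\[\frac{1}{n(n+1)}\le\kappa(M)\le\frac{128}{(n-19)(n-23)} .\]
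\end{theorem}

The phenomenon is not limited to geodesics. For the simplest type, a principal covering $M_I$ contains a totally geodesic surface of area $O(\vol(M_I)^{6/(n(n+1))})$, obtained by lifting a fixed one (see Belolipetsky \cite{Bel13}). We show that a bound of the same form holds for every congruence covering.

\begin{theorem}\label{sub}
Let $M$ be a closed arithmetic hyperbolic $n$-manifold of simplest type, and let $j\ge2$ satisfy $n>2j+5$. Every congruence covering $M'\to M$ contains an immersed closed totally geodesic $j$-manifold of volume at most
\[c\,\vol(M')^{\frac{32j(j+1)}{(n-2j-5)^2}},\]
where $c$ depends only on $M$.
\end{theorem}

For fixed $j$, the order $n^{-2}$ of the exponent is optimal. This follows from Example \ref{known}(iii) and from \eqref{ball} applied to the submanifold.

The article is organised as follows. Section \ref{back} collects the facts we need on quadratic forms, spin groups and congruence coverings.

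Theorems \ref{main} and \ref{all} are proved in Section \ref{short}. The argument adapts Bochert's bound for the index of a primitive permutation group \cite{Boc89}, which rests on the fact that two permutations whose supports share one point have a $3$-cycle as their commutator. Here the supports are two subspaces which share one line. The pigeonhole principle provides an element of small displacement supported on each, and strong approximation conjugates their commutator into the covering group.

Theorem \ref{sub} is proved in Section \ref{geod}. There we show that a congruence subgroup contains a conjugate of a principal congruence subgroup of a smaller spin group, with a level which is a small power of the index. The tools are a Heisenberg subgroup and an adelic version of an argument of Flanders \cite{Fla62} on spaces of matrices of bounded rank.

\section{Background}\label{back}

\subsection{Number theoretic tools}\label{nt}

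Let $K\subset\R$ be a totally real number field with ring of integers $\cO_K$, and let $\N(I)$ denote the norm of an ideal $I$. The letter $v$ always stands for a finite place of $K$. The completion $K_v$ has valuation ring $\cO_v$, and its absolute value is normalised by $|x|_v=[\cO_v:x\cO_v]^{-1}$ for nonzero $x\in\cO_v$. We write $\A$ for the ring of finite ad\`eles and $\hO=\prod_v\cO_v$. ``Almost all'' means all but finitely many.

A quadratic form $f$ has the bilinear form $\langle x,y\rangle=f(x+y)-f(x)-f(y)$. We use the following local facts \cite[\S\S63, 91, 92]{OM}.
\begin{enumerate}[label=(\alph*)]
\item\label{fa} A nondegenerate quadratic space over $K_v$ embeds isometrically in any nondegenerate space whose dimension is larger by at least $3$. In dimension at least $3$, the spinor norm maps the special orthogonal group onto $K_v^\times/K_v^{\times2}$.
\item\label{fb} Suppose that $v\nmid2$. A unimodular $\cO_v$-lattice embeds in any unimodular lattice of larger rank. An isometry between unimodular sublattices of a unimodular lattice extends to the whole lattice. In rank at least $2$, the spinor norms of the proper isometries of a unimodular lattice are exactly the classes of units.
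\end{enumerate}

\subsection{Arithmetic hyperbolic manifolds}\label{arith}

Let $(V,f)$ be an anisotropic quadratic space of dimension $n+1$ over $K$. Assume that $f$ has signature $(n,1)$ at the given embedding $K\subset\R$ and is positive definite at all the others. Let $G=\Spin(V)$, realised in the even Clifford algebra $C_0(V)$. The action on $V\otimes_K\R$ gives a homomorphism $\pi\colon G(K)\to\mathrm{Isom}(\Hy^n)$ with finite kernel.

A nondegenerate subspace $W$ of $V$, or of $V_v=V\otimes_K K_v$, determines a subgroup $\Spin(W)$, which fixes $W^\perp$ pointwise. The spin groups of two orthogonal subspaces commute. If $L$ is a lattice spanning $W$ on which $f$ is integral, and $J$ is a nonzero ideal, we put
\begin{align*}
\Spin(L)&=\Spin(W)\cap C_0(L),\\
\Spin(L,J)&=\Spin(W)\cap\bigl(1+JC_0(L)\bigr).
\end{align*}

Fix such a lattice $L$ spanning $V$. Then $U=\prod_v\Spin(L_v)$ is a compact open subgroup of $G(\A)$, and $\Lambda=G(K)\cap U$ acts properly and cocompactly on $\Hy^n$. A closed manifold $\Gamma\backslash\Hy^n$ is \emph{arithmetic of simplest type} if a conjugate of $\Gamma$ is commensurable with such a group $\pi(\Lambda)$. We always replace $\Gamma$ by this conjugate.

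For $n\neq3,7$ there is only one other type (see \cite{LM93}). In it $n=2t-1$, and $G$ is the simply connected cover of $\SU(h)$, where $h$ is a skew-Hermitian form on $D^t$ and $D$ is a quaternion division algebra over $K$ which splits at every real place. At each real place $h$ corresponds to a quadratic form of dimension $2t$, and these forms are required to have the signatures above. In this case $U$ denotes any compact open subgroup of $G(\A)$, and again $\Lambda=G(K)\cap U$.

For both types, the strong approximation theorem \cite[Theorem 7.12]{PR94} states that $G(K)$ is dense in $G(\A)$. Hence
\begin{equation}\label{sa}
G(\A)=H\,G(K)\quad\text{and}\quad U=H\Lambda
\end{equation}
for every open subgroup $H<U$.

\subsection{Congruence coverings}\label{cong}

Let $M=\Gamma\backslash\Hy^n$ be a closed arithmetic manifold of either type.

\begin{definition}
A finite covering $M'=\Gamma'\backslash\Hy^n$ of $M$ is a \emph{congruence covering} if $\Gamma'$ contains $\Gamma\cap\pi(\Lambda\cap U')$ for some open subgroup $U'<U$.
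\end{definition}

For the simplest type, the principal covering $M_I$ is the one with group $\Gamma\cap\pi(\Spin(L,I))$.

Fix a torsion-free normal subgroup $\Lambda_0$ of finite index in $\Lambda$ with $\pi(\Lambda_0)\subset\Gamma$. For $1\ne\lambda\in\Lambda_0$, the isometry $\pi(\lambda)$ is loxodromic, and we denote its translation length by $\ell(\lambda)$. From now on, $c$ denotes a positive constant which may change from line to line. It may depend on the fixed data, but never on the covering or on the open subgroup under consideration.

\begin{lemma}\label{toH}
For every congruence covering $M'=\Gamma'\backslash\Hy^n$ of $M$, there is an open subgroup $H<U$ such that
\[\pi(\Lambda_0\cap H)\subset\Gamma'\quad\text{and}\quad[U:H]\le c\vol(M').\]
\end{lemma}

\begin{proof}
We may assume that $U'$ is normal in $U$. Let $\Lambda'=\Lambda_0\cap\pi^{-1}(\Gamma')$ and $H=\Lambda'U'$. Since $\Lambda_0\cap U'\subset\Lambda'$, we have $\Lambda_0\cap H=\Lambda'$. By \eqref{sa},
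\[[U:H]\le[\Lambda:\Lambda']\le[\Lambda:\Lambda_0][\Gamma:\Gamma'].\qedhere\]
\end{proof}

\section{Short geodesics in congruence coverings}\label{short}

\subsection{Construction}

In this subsection $G=\Spin(V)$ and $n\ge10$. Our goal is the following statement.

\begin{prop}\label{key}
Let $\Lambda_0$ be any torsion-free normal subgroup of finite index in $\Lambda$. For every open subgroup $H<U$ there is an element $1\neq\lambda\in\Lambda_0\cap H$ with
\[\ell(\lambda)\le\frac{32}{(n-7)(n-9)}\log[U:H]+c.\]
\end{prop}

We begin with two lemmas on groups. Our convention is $[x,y]=xyx^{-1}y^{-1}$.

\begin{lemma}\label{comm}
Let $X_0<X$ and $Y_0<Y$ be subgroups of a group, such that $X_0$ centralises $Y$ and $Y_0$ centralises $X$. For $x\in X$, $y\in Y$, $a,a'\in X_0$ and $b,b'\in Y_0$,
\[[axa',byb']=(ab)\,[x,y]\,(ab)^{-1}.\]
\end{lemma}

\begin{proof}
As $a$ and $a'$ commute with $byb'$, the left side equals $a[x,byb']a^{-1}$. As $b$ and $b'$ commute with $x$, we have $[x,byb']=b[x,y]b^{-1}$.
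\end{proof}

Given an open subgroup $H<U$ and a closed subgroup $X<U$, write $\ind(X)=[X:X\cap H]$. This function is monotone in $X$ and is bounded by $[U:H]$.

\begin{lemma}\label{pigeon}
Let $X_0<X$ be closed subgroups of $U$, and let $x_1,\dots,x_r\in X$ with $r>\ind(X)/\ind(X_0)$. Then the double coset $X_0\,x_k^{-1}x_l\,X_0$ meets $H$ for some $k\ne l$.
\end{lemma}

\begin{proof}
The set $(X\cap H)X_0$ consists of $\ind(X_0)$ cosets of $X\cap H$. Its normalised Haar measure in $X$ is therefore $\ind(X_0)/\ind(X)$, so two of the sets $(X\cap H)X_0x_k^{-1}$ intersect. If $hax_k^{-1}=h'a'x_l^{-1}$ with $h,h'\in H$ and $a,a'\in X_0$, then $ax_k^{-1}x_la'^{-1}=h^{-1}h'\in H$.
\end{proof}

Next we choose two chains of subgroups of $U$, independently of $H$. Put $m=n-9$, and fix a value $\alpha\in f(V)$ which is negative in $\R$. By \ref{fa}, every $V_v$ has an orthogonal decomposition
\[V_v=S_v\perp K_vu_{1,v}\perp\dots\perp K_vu_{m,v}\perp T_v,\]
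where $f(u_{p,v})=\alpha$ for all $p$ and $\dim S_v=\dim T_v=5$. By \ref{fb}, for almost all $v$ we may take it to come from a decomposition of $L_v$ into unimodular lattices, with $u_{p,v}\in L_v$. Note that for $m\ge2$ no such decomposition exists over $K$, because of the signature. Let
\begin{align*}
A_{p,v}&=S_v\perp K_vu_{1,v}\perp\dots\perp K_vu_{p,v} &&(0\le p\le m),\\
B_{p,v}&=K_vu_{p,v}\perp\dots\perp K_vu_{m,v}\perp T_v &&(1\le p\le m+1),
\end{align*}
and define
\[X_p=U\cap\prod_v\Spin(A_{p,v}),\qquad Y_p=U\cap\prod_v\Spin(B_{p,v}).\]
The groups $X_p$ increase with $p$ and the groups $Y_p$ decrease. Moreover, $X_{p-1}$ centralises $Y_p$ and $Y_{p+1}$ centralises $X_p$.

The next lemma places lattices of hyperbolic subspaces inside these groups.

\begin{lemma}\label{frame}
Let $1\le p\le m$ and $q=m+1-p$. There are a vector $z\in V$ with $f(z)=\alpha$, mutually orthogonal subspaces $E,F\subset z^\perp$ of dimensions $p+1$ and $q+1$, and an element $g=(g_v)\in U$, such that for all $v$
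\[g_vz=u_{p,v},\qquad g_vE_v\subset A_{p-1,v},\qquad g_vF_v\subset B_{p+1,v}.\]
\end{lemma}

\begin{proof}
Choose any $z$, $E$ and $F$ as in the statement. The space $W=Kz\perp E\perp F$ is nondegenerate and has codimension $6$. We have $\dim A_{p-1,v}=p+4$ and $\dim B_{p+1,v}=q+4$. By \ref{fa}, there is an isometric embedding $W_v\to V_v$ which sends $z$ to $u_{p,v}$, $E_v$ into $A_{p-1,v}$ and $F_v$ into $B_{p+1,v}$. By Witt's theorem it extends to an isometry of $V_v$. After precomposing with an isometry of $W_v^\perp$, we may assume that the extension has determinant $1$ and trivial spinor norm. It then lifts to some $g_v\in G(K_v)$.

For almost all $v$ the lattices involved are unimodular, and \ref{fb} allows each of these steps to be performed within $L_v$. This gives $g_v\in\Spin(L_v)$ for almost all $v$, so $g\in G(\A)$. By \eqref{sa}, $g=g'\gamma$ with $g'\in U$ and $\gamma\in G(K)$. Now replace $(z,E,F,g)$ by $(\gamma z,\gamma E,\gamma F,g')$.
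\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
For $1\le p\le m$ put
\[i_p=\frac{\ind(X_p)}{\ind(X_{p-1})},\qquad j_p=\frac{\ind(Y_p)}{\ind(Y_{p+1})}.\]
These numbers are at least $1$, and their products telescope:
\begin{equation}\label{tele}
\prod_{p=1}^m i_p\le[U:H],\qquad\prod_{p=1}^m j_p\le[U:H].
\end{equation}
Let $\ell_0$ be the least translation length of a nontrivial element of $\Lambda_0\cap H$.

\medskip
\noindent\textbf{Claim.} For $1\le p\le m$ and $q=m+1-p$,
\[\ell_0\le\frac4p\log i_p+\frac4q\log j_p+c.\]

Take $z,E,F,g$ from Lemma \ref{frame}. They do not depend on $H$. Let $o\in\Hy^n$ be the point defined by $z$. The group $\Delta=\Lambda_0\cap\Spin(Kz\perp E)$ acts cocompactly on a totally geodesic copy of $\Hy^{p+1}$ through $o$. Hence there is $c_0\in(0,1]$ such that, for every $R\ge0$, the orbit of $o$ under $\Delta$ has at least $c_0e^{pR}$ points within distance $R$ of $o$. Choose $R$ with $c_0e^{pR}=2i_p$, and let $x_1,\dots,x_r\in\Delta$, with $r>i_p$, send $o$ to distinct points of this ball.

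By Lemma \ref{frame}, $g\Delta g^{-1}\subset X_p$. Applying Lemma \ref{pigeon} to $X_{p-1}<X_p$ and the elements $gx_kg^{-1}$, we obtain $x=x_k^{-1}x_l\in\Delta$ and $a,a'\in X_{p-1}$ with
\[a\,gxg^{-1}a'\in H,\qquad 0<d(o,xo)\le2R\le\frac2p\log i_p+c.\]
In the same way we find $y\in\Lambda_0\cap\Spin(Kz\perp F)$ and $b,b'\in Y_{p+1}$ with
\[b\,gyg^{-1}b'\in H,\qquad 0<d(o,yo)\le\frac2q\log j_p+c.\]

By Lemma \ref{comm}, the commutator of these two elements of $H$ is
\[(abg)\,[x,y]\,(abg)^{-1}.\]
Use \eqref{sa} to write $abg=h\gamma$ with $h\in H$ and $\gamma\in\Lambda$. Then $\lambda=\gamma[x,y]\gamma^{-1}$ lies in $H$. It also lies in $\Lambda_0$, because $\Lambda_0$ is normal in $\Lambda$.

We check that $\lambda\ne1$. Write $xz=\xi z+e$ and $yz=\eta z+e'$, with $e\in E$ and $e'\in F$. Here $\xi=\cosh d(o,xo)>1$ and $\eta=\cosh d(o,yo)>1$, so $e$ and $e'$ are nonzero. Since $x$ fixes $F$ and $y$ fixes $E$ pointwise,
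\[xyz-yxz=(\eta-1)e-(\xi-1)e'\neq0.\]
Thus $x$ and $y$ do not commute. Finally, the triangle inequality gives
\[\ell(\lambda)\le d(o,[x,y]o)\le2d(o,xo)+2d(o,yo),\]
which proves the Claim.

\medskip
Multiplying the Claim by $\min(p,q)$, we get $\min(p,q)(\ell_0-c)\le4\log(i_pj_p)$. We sum over $p$, using \eqref{tele} and
\[\sum_{p=1}^m\min(p,m+1-p)=\Bigl\lfloor\frac{(m+1)^2}{4}\Bigr\rfloor\ge\frac{m(m+2)}4 .\]
The result is $\ell_0\le\frac{32}{m(m+2)}\log[U:H]+c$, and $m(m+2)=(n-9)(n-7)$.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Theorem \ref{main}]
Given $M'$, apply Proposition \ref{key} to the subgroup $H$ of Lemma \ref{toH}. The axis of $\pi(\lambda)\in\Gamma'$ projects to a closed geodesic of $M'$ of length at most $\ell(\lambda)$. This gives the upper bound. The lower bound for $\kappa(M)$ is Example \ref{known}(iii). It holds throughout the commensurability class, since $M_I$ covers $\pi(\Spin(L,I))\backslash\Hy^n$ with bounded degree.
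\end{proof}

The second type is reduced to the first by means of a totally geodesic subspace of about half the dimension.

\begin{lemma}\label{half}
Let $G$ be defined by a skew-Hermitian form $h$ on $D^t$ as in \S\ref{arith}, with $t\ge5$. There are a totally real quadratic extension $K'/K$, a quadratic space $V'$ over $K'$ of dimension $t-2$ with the signatures required in \S\ref{arith}, and a $K$-homomorphism
\[\varphi\colon\mathrm{Res}_{K'/K}\Spin(V')\to G\]
which admits an equivariant totally geodesic isometric embedding $\Hy^{t-3}\to\Hy^n$.
\end{lemma}

\begin{proof}
As $D$ splits at the real places, weak approximation gives a pure quaternion $y$ with $y^2$ totally positive. Let $K'=K(y)$, and let $z\ne0$ be a pure quaternion with $zy=-yz$. All elements of $zK'$ are pure.

At a real place of $K$, with extensions $\sigma_1,\sigma_2$ to $K'$, identify $D\otimes\R$ with $\mathrm{M}_2(\R)$ so that $y$ is diagonal and $z$ is antidiagonal. For $a\in K'^\times$, the skew-Hermitian form of rank one with coefficient $za$ then corresponds to the binary quadratic form with diagonal coefficients $c_1\sigma_1(a)$ and $c_2\sigma_2(a)$. Here $c_1,c_2\in\R^\times$ do not depend on $a$. Choose $a_1,\dots,a_{t-2}\in K'$ so that all these coefficients are positive at all real places, except that $c_1\sigma_1(a_1)<0$ at the given embedding of $K$.

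We use two facts from \cite[Chapter 10, \S\S3--4]{Sch85}. Over a $p$-adic quaternion division algebra, a nondegenerate skew-Hermitian form of rank at least $3$ represents every nonzero pure quaternion. Over $D$, such a form represents a nonzero pure quaternion whenever it does so at every place. At the split finite places the local condition follows from \ref{fa}, and at the real places it follows from our choice of signs. We can therefore find, one after another, orthogonal vectors $e_1,\dots,e_{t-2}\in D^t$ with $h(e_i,e_i)=za_i$.

Let $V'$ be their $K'$-span. Since $\bar bz=zb$ for $b\in K'$, we have
\[h\Bigl(\sum e_ib_i,\sum e_ib_i'\Bigr)=z\sum a_ib_ib_i'\qquad(b_i,b_i'\in K').\]
Hence an isometry of the form $f'=\sum a_ix_i^2$ on $V'$ extends $D$-linearly to an isometry of $h$ which is the identity on the orthogonal complement. The resulting map $\mathrm{Res}_{K'/K}\SO(f')\to\SU(h)$ lifts to the simply connected covers, and this defines $\varphi$.

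At the given embedding of $K$, the image acts block diagonally on the subspace with form $c_1f'^{\sigma_1}\perp c_2f'^{\sigma_2}$. The first block has signature $(t-3,1)$ and gives the required copy of $\Hy^{t-3}$. At all other embeddings of $K'$ the form $f'$ is definite. Multiplying $f'$ by an element of $K'$ normalises the signs without changing the group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
By Theorem \ref{main}, we may assume that $M$ is of the second type. Let $U_1$ and $\Lambda_1$ be the groups attached to a lattice in the space $V'$ of Lemma \ref{half}. Fix a torsion-free normal subgroup $\Lambda_{1,0}$ of finite index in $\Lambda_1$ with $\varphi(\Lambda_{1,0})\subset\Lambda_0$.

Given $M'$, take $H$ from Lemma \ref{toH}. The open subgroup $H_1=U_1\cap\varphi^{-1}(H)$ has index at most $c[U:H]$ in $U_1$. Apply Proposition \ref{key} to $H_1$, in dimension $n'=t-3=(n-5)/2\ge10$. It yields $\lambda\in\Lambda_{1,0}\cap H_1$, and $\varphi(\lambda)\in\Lambda_0\cap H$ has the same translation length as $\lambda$. Hence
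\[\kappa(M)\le\frac{32}{(n'-7)(n'-9)}=\frac{128}{(n-19)(n-23)}.\]

For the lower bound we use the standard congruence argument (compare \cite{BS94,Gro96}). View $D^t$ as a $K$-vector space of dimension $2n+2$, and fix an $\cO_K$-lattice in it which is preserved by $U$. For a prime ideal $\fp$, let $U(\fp)<U$ be the kernel of the action on this lattice modulo $\fp$. Let $M_\fp$ be the covering with group $\Gamma\cap\pi(\Lambda\cap U(\fp))$. Its volume is at most $c\,\N(\fp)^{\dim G}$, where $\dim G=n(n+1)/2$.

Suppose that $\lambda\in\Lambda\cap U(\fp)$ has translation length $\ell>0$. At the given embedding of $K$, it has the eigenvalues $e^{\ell}$ and $e^{-\ell}$ twice each. Its remaining eigenvalues, and all its eigenvalues at the other embeddings, have modulus $1$. The characteristic polynomial of $\lambda-1$ is congruent to $X^{2n+2}$ modulo $\fp$, but is not equal to it. So it has a nonzero coefficient in $\fp$, whose norm is at most $ce^{2\ell}$ in absolute value. It follows that $\sys(M_\fp)\ge\frac12\log\N(\fp)-c$. Letting $\N(\fp)\to\infty$, we obtain $\kappa(M)\ge\frac1{n(n+1)}$.
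\end{proof}

\section{Totally geodesic submanifolds of small volume}\label{geod}

We return to $G=\Spin(V)$. Theorem \ref{sub} will follow from a comparison between level and index.

\begin{prop}\label{level}
Let $W\subset V$ be a nondegenerate subspace of dimension $k\ge3$, with $n>2k+3$. For every open subgroup $H<U$ there are a nonzero ideal $J\subset\cO_K$ and an element $\gamma\in G(K)$ such that
\[\gamma\Spin(L\cap W,J)\gamma^{-1}\subset H\quad\text{and}\quad\N(J)\le c\,[U:H]^{\frac{64}{(n-2k-3)^2}}.\]
\end{prop}

We first prove a lemma on alternating forms. Let $P=\hO^a=\prod_vP_v$. For an alternating $\hO$-bilinear form $\omega\colon P\times P\to\A$, define
\[|\omega|=\bigl[P:\{x\in P\mid\omega(x,P)\subset\hO\}\bigr].\]
In a suitable basis of $P_v$, the matrix of $\omega_v$ is block diagonal with blocks $\left(\begin{smallmatrix}0&w_{v,i}\\-w_{v,i}&0\end{smallmatrix}\right)$, followed by a zero if $a$ is odd, where $|w_{v,1}|_v\ge|w_{v,2}|_v\ge\cdots$. In terms of this normal form,
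\begin{equation}\label{size}
|\omega|=\prod_v\prod_i\max(1,|w_{v,i}|_v)^2.
\end{equation}

\begin{lemma}\label{flanders}
Let $s\ge0$ and $a\ge2s+2$. Let $\Omega$ be a compact additive group of alternating forms $P\times P\to\A$ which contains all the $\hO$-valued ones, and suppose that $|\omega|\le R$ for all $\omega\in\Omega$. Then there are a nonzero ideal $I\subset\cO_K$ and direct summands $Q_v\subset P_v$ of corank $2s$ such that
\[\N(I)\le cR^{\frac1{2s+2}}\quad\text{and}\quad I\,\omega_v(Q_v,Q_v)\subset\cO_v\]
for all $\omega\in\Omega$ and all $v$. The constant $c$ depends only on $K$ and $a$.
\end{lemma}

\begin{proof}
The group $\Omega$ is a product of $\Z_p$-lattices $\Omega_p$ over the rational primes $p$, each of rank $\rho=[K:\Q]\,a(a-1)/2$. Choose a basis of $\Omega_p$, and let $\omega(x)$ be the element with coordinates $x\in\Z_p^\rho$. For $v\mid p$ and $j\in\{s,s+1\}$, the principal Pfaffians of order $2j$ of $\omega(x)_v$ are polynomials in $x$ over $K_v$, of degree at most $j$. The Pfaffian of order $0$ is $1$. Let $\delta_{v,j}>0$ be the largest absolute value of a coefficient of any of them. A change of basis of $P_v$ transforms these Pfaffians by an invertible integral matrix, so $\delta_{v,j}$ does not depend on the basis.

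\medskip
\noindent\textbf{Claim.} There is $x\in\Z_p^\rho$ such that, for all $v\mid p$ and $j\in\{s,s+1\}$, some principal Pfaffian of order $2j$ of $\omega(x)_v$ has absolute value at least $c_p\delta_{v,j}$. Here $c_p\in(0,1]$ depends only on $p$, $K$ and $a$, and $c_p=1$ if $p>a[K:\Q]$.

\medskip
For each pair $(v,j)$, take a Pfaffian which attains $\delta_{v,j}$, and scale it so that its largest coefficient is a unit. The degrees of these polynomials add up to at most $a[K:\Q]$. If $p>a[K:\Q]$, embed the residue fields in $\overline{\mathbb F}_p$. The product of the reduced polynomials is nonzero and has degree less than $p$, so it has a nonzero value on $\mathbb F_p^\rho$. This proves the Claim with $c_p=1$.

For each of the remaining primes, the possible tuples $(F_{v,j})$ of scaled polynomials lie in a compact set of tuples of nonzero polynomials, which depends only on $p$, $K$ and $a$. On this set the function $\max_x\min_{v,j}|F_{v,j}(x)|_v$ is continuous and positive, and we let $c_p$ be its minimum. The Claim follows.

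\medskip
Let $\omega^0\in\Omega$ have these elements $\omega(x)$ as its components. Fix $v\mid p$ and a basis $e_1,\dots,e_a$ of $P_v$ in which $\omega_v^0$ is in normal form. We drop $v$ from the notation. The largest Pfaffian of order $2j$ of $\omega^0$ has absolute value $|w_1\cdots w_j|$, so
\begin{equation}\label{delta}
\delta_j\le c_p^{-1}|w_1\cdots w_j|\qquad(j=s,s+1).
\end{equation}

Let $\omega\in\Omega$ and let $y$ be a variable. The form $\omega^0+y\omega$ is obtained from $\omega(x)$ by an integral affine substitution. Its principal Pfaffians of order $2j$ are thus polynomials in $y$ whose coefficients are bounded by $\delta_j$. For $2s<i<l$, consider the Pfaffian on the indices $1,\dots,2s,i,l$. Every term which does not pair $i$ with $l$ is divisible by $y^2$. The coefficient of $y$ is therefore
\[w_1\cdots w_s\,\omega(e_i,e_l)+\beta\,\omega^0(e_i,e_l),\]
where $\beta$ is the coefficient of $y$ in the Pfaffian on $1,\dots,2s$. We have $|\beta|\le\delta_s$ and $|\omega^0(e_i,e_l)|\le|w_{s+1}|$. By \eqref{delta},
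\[|\omega(e_i,e_l)|\le\frac{\max(\delta_{s+1},\,\delta_s|w_{s+1}|)}{|w_1\cdots w_s|}\le c_p^{-1}|w_{s+1}|.\]

Let $Q_v$ be the span of $e_{2s+1},\dots,e_a$, and let $I$ be the largest ideal with $I\omega_v(Q_v,Q_v)\subset\cO_v$ for all $\omega$ and $v$. By the last inequality and \eqref{size},
\[\N(I)\le c\prod_v\max(1,|w_{v,s+1}|_v)\le c\,|\omega^0|^{\frac1{2s+2}}\le cR^{\frac1{2s+2}}.\qedhere\]
\end{proof}

We call an $\cO_v$-lattice \emph{split} of rank $2r$ if it has a basis $u_1,\dots,u_r$, $u_1',\dots,u_r'$ with $f\bigl(\sum x_iu_i+\sum y_iu_i'\bigr)=\sum x_iy_i$. For $r\ge3$, its spin group is the simply connected Chevalley group of type $D_r$ over $\cO_v$ (see \cite[Appendix C]{Con14}). The root subgroups of the roots $\varepsilon_i+\varepsilon_j$ and $-\varepsilon_i-\varepsilon_j$ consist of the elements $1+\tau u_iu_j$ and $1+\tau u_i'u_j'$ respectively, with $\tau\in\cO_v$.

\begin{lemma}\label{splitlevel}
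Let $k\ge3$ and $n>2k+3$. For every open subgroup $H<U$ there are split lattices $\cH_v'\subset V_v$ of rank $2k$ and a nonzero ideal $J$ such that $\Spin(\cH_v',J)\subset H$ for every $v$, and
\[\N(J)\le c\,[U:H]^{\frac{64}{(n-2k-3)^2}}.\]
\end{lemma}

\begin{proof}
Put $r=\lfloor n/2\rfloor-1$, so that $r-k\ge(n-2k-3)/2>0$. By \ref{fa} and \ref{fb}, we can fix split lattices $\cH_v\subset V_v$ of rank $2r$, with $\cH_v\subset L_v$ for almost all $v$. The intersection of $H$ with the compact group $\prod_v\Spin(\cH_v)$ has index $\nu\le c[U:H]$ in that group. Set
\[s=\Bigl\lfloor\frac{r-k}8\Bigr\rfloor,\qquad a=k+4s,\qquad b=r-a\ge\frac{r-k}2 .\]
Write $\prod_v\cH_v=(P\oplus P')\perp\cH_0$, where $P$ and $P'$ are dual totally isotropic $\hO$-modules of rank $a$, and $\cH_0$ is split of rank $2b$.

\medskip
\noindent\emph{Step 1: a Heisenberg group.} Let $\mathcal N$ be the group of $\hO$-points of the unipotent radical of the stabiliser of $P$. It is generated by the elements $1+xu$ with $x\in P$ and $u\in P\oplus\cH_0$. Those with $u\in P$ generate a central subgroup $Z\cong\bigwedge^2P$, and $\mathcal N/Z\cong P\otimes\cH_0$. In the Clifford algebra,
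\begin{equation}\label{heis}
[1+xu,\,1+x'u']=1-\langle u,u'\rangle\,xx'\qquad(x,x'\in P,\ u,u'\in\cH_0).
\end{equation}

Fix a character $\psi$ of $\A$ such that $\psi(\tau\hO)=1$ if and only if $\tau\in\hO$. The characters of $Z$ are the functions $\psi\circ\omega$, where $\omega$ is an alternating form $P\times P\to\A$. Let $\Omega$ be the group of forms for which this character is trivial on $Z\cap H$. It contains the $\hO$-valued forms with finite index.

Let $\omega\in\Omega$. The pairing $(g,g')\mapsto\psi(\omega([g,g']))$ is a bicharacter of $\mathcal N/Z$. By \eqref{heis} and the unimodularity of $\cH_0$, its radical is
\[\{x\in P\mid\omega(x,P)\subset\hO\}\otimes\cH_0,\]
which has index $|\omega|^{2b}$. The image of $\mathcal N\cap H$ is isotropic, since its commutators lie in $Z\cap H$. An isotropic subgroup for a nondegenerate bicharacter on a group of order $|\omega|^{2b}$ has index at least $|\omega|^b$. Hence
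\[|\omega|^b\le[\mathcal N:\mathcal N\cap H]\le\nu .\]

We apply Lemma \ref{flanders} with $R=\nu^{1/b}$. Since $2b(s+1)\ge(r-k)^2/8$, the resulting ideal satisfies $\N(I)\le c\nu^{8/(r-k)^2}$. For $x,x'\in Q_v$ and $\tau\in I\cO_v$, the element $1+\tau xx'$ is killed by every character of $Z/(Z\cap H)$, so it lies in $H$. The same argument for $P'$ gives an ideal $I'$ and summands $Q_v'\subset P_v'$. The ideal $J=II'$ satisfies
\[\N(J)\le c\,\nu^{16/(r-k)^2}\le c\,[U:H]^{64/(n-2k-3)^2}.\]

\medskip
\noindent\emph{Step 2: generation.} Fix $v$. Over the residue field, the pairing between $Q_v$ and $Q_v'$ has rank at least $a-4s=k$. So there are $u_1,\dots,u_k\in Q_v$ and $u_1',\dots,u_k'\in Q_v'$ with $\langle u_i,u_j'\rangle=\delta_{ij}$. They span a split lattice $\cH_v'$. Let $x_\theta(\tau)$ denote the root elements of $\Spin(\cH_v')$, and regard $I,I',J$ as ideals of $\cO_v$.

By Step 1, $H$ contains $x_{\varepsilon_i+\varepsilon_j}(I)$ and $x_{-\varepsilon_i-\varepsilon_j}(I')$ for all $i\ne j$. As $k\ge3$, we can write $\varepsilon_i-\varepsilon_j=(\varepsilon_i+\varepsilon_l)+(-\varepsilon_j-\varepsilon_l)$ with $l\ne i,j$. The commutator relations then show that $H$ contains $x_\theta(J)$ for every root $\theta$. If $J=\cO_v$ we are done, because a simply connected Chevalley group over a local ring is generated by its root subgroups.

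Otherwise $\Spin(\cH_v',J)$ lies in the big cell. It is generated by the groups $x_\theta(J)$ and by the congruence subgroup of level $J$ of the maximal torus. The coroots of the roots $\theta=\varepsilon_i+\varepsilon_j$ generate the coroot lattice, again because $k\ge3$. It therefore suffices to show that $\theta^\vee(1+J)\subset H$ for these roots. For $\tau\in I$, $\tau'\in I'$ and $w=1+\tau\tau'$, this follows from the identity
\[\begin{pmatrix}1&\tau\\0&1\end{pmatrix}\begin{pmatrix}1&0\\\tau'&1\end{pmatrix}
=\begin{pmatrix}1&0\\\tau'/w&1\end{pmatrix}\begin{pmatrix}w&0\\0&w^{-1}\end{pmatrix}\begin{pmatrix}1&\tau/w\\0&1\end{pmatrix}\]
in the copy of $\mathrm{SL}_2$ attached to $\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{level}]
Take $\cH_v'$ and $J$ from Lemma \ref{splitlevel}, and put $L'=L\cap W$. In a basis $e_1,\dots,e_k$ of $L_v'$, write $f=\sum_{i\le j}\beta_{ij}x_ix_j$ with $\beta_{ij}\in\cO_v$. The map
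\[e_i\mapsto u_i+\sum_{j\ge i}\beta_{ij}u_j'\]
is an isometric embedding $L_v'\to\cH_v'$. Since $\dim W^\perp\ge3$, it is induced by some $g_v\in G(K_v)$, as in the proof of Lemma \ref{frame}. Conjugation by $g_v$ maps $C_0(L_v')$ into $C_0(\cH_v')$, and so
\[g_v\Spin(L_v',J)g_v^{-1}\subset H.\]

For almost all $v$, the group $H$ contains $\Spin(L_v)$, and we may replace $g_v$ by $1$ without losing this inclusion. Then $g=(g_v)\in G(\A)$. As $H$ is closed, it contains $g\bigl(\prod_v\Spin(L_v',J)\bigr)g^{-1}$. By \eqref{sa}, $g=h\gamma$ with $h\in H$ and $\gamma\in G(K)$, and this $\gamma$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sub}]
Fix a subspace $W\subset V$ of dimension $k=j+1$ and signature $(j,1)$, and put $L'=L\cap W$. The group $\Spin(L')$ acts cocompactly on a totally geodesic subspace $\Hy^j\subset\Hy^n$. For every nonzero ideal $J$,
\[[\Spin(L'):\Spin(L',J)]\le c\,\N(J)^{j(j+1)/2}.\]
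Indeed, $\Spin(W)$ has dimension $j(j+1)/2$. At the places of good reduction, the corresponding local bound holds with constant $1$, by smoothness and the order formulae for finite spin groups. At each of the finitely many other places it holds with some constant, since $\Spin(L_v')$ is a compact $K_v$-analytic group of that dimension.

Given $M'=\Gamma'\backslash\Hy^n$, take $H$ from Lemma \ref{toH}, and then take $J$ and $\gamma$ from Proposition \ref{level}. The group $\gamma\Spin(L',J)\gamma^{-1}$ lies in $\Lambda\cap H$. Its intersection $\Sigma$ with $\Lambda_0$ has index at most $[\Lambda:\Lambda_0]$ in it, and $\pi(\Sigma)\subset\Gamma'$. Hence the closed manifold $\pi(\Sigma)\backslash\gamma\Hy^j$ has a totally geodesic immersion into $M'$. Since $n-2k-3=n-2j-5$, its volume is at most
\[c\,\N(J)^{j(j+1)/2}\le c\,\vol(M')^{\frac{32j(j+1)}{(n-2j-5)^2}}.\qedhere\]
\end{proof}

\end{document}
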